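# Holonomy and constant mean curvature discs bounded by a circle

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

This paper concerns smooth immersions $f$ of the closed disc $D$ into an oriented Riemannian three-manifold $M$ that satisfy

$$\Delta f=2HN\ \text{ in } D,\qquad f:\partial D\to\Gamma\ \text{ is a diffeomorphism}.\tag{1.1}$$

Here $\Delta f$ is the tension field for the induced metric, $N$ is the unit normal, $H$ is a constant and $\Gamma$ is a circle.

We take $M$ to be simply connected and homogeneous, with an isometry group of dimension at least four. Thus $M$ is a space form $M^3(c)$, $c\in\{0,\pm1\}$ after scaling, or a space $\mathbb E(\kappa,\tau)$ with $\kappa\ne4\tau^2$. The latter fibres over the surface $M^2(\kappa)$ of curvature $\kappa$, with bundle curvature $\tau$. This family consists of $S^2\times\mathbb R$, $\mathbb H^2\times\mathbb R$, the Heisenberg group, the Berger spheres and $\widetilde{PSL}_2(\mathbb R)$. A *circle* is a nonconstant orbit of the rotations about a geodesic. In $\mathbb E(\kappa,\tau)$ that geodesic is required to be a fibre, and the orbit is required not to be one.

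Immersed spheres of constant mean curvature in these spaces are rotational, by Hopf [Ho] and Abresch–Rosenberg [AR1, AR2]. The corresponding statement for discs is a long-standing conjecture already in $\mathbb R^3$: *a solution of (1.1) with $H\neq 0$ is a spherical cap*. See [BEMR] and the book [Lo2]. Some topological hypothesis is needed, since Kapouleas [Ka] constructed surfaces of every genus $g\ge3$ bounded by a circle.

The conjecture was proved when $|H|$ equals the curvature of $\Gamma$ [BE], when the area does not exceed that of the larger cap [LM], and for stable discs in space forms [ALP]. The maximum principle settles the ranges $|H|\le1$ in $\mathbb H^3$ [Lo1] and $|H|\le\frac12$ in $\mathbb H^2\times\mathbb R$ [NEST]. In general both classical tools fail. Alexandrov reflection needs embeddedness, and Hopf's argument needs the contact angle along $\Gamma$ to be constant, which (1.1) does not prescribe.

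Our main result removes all additional hypotheses, in all of these geometries.

**Theorem 1.1.** *Let $M$ be as above, let $\Gamma\subset M$ be a circle and let $H\in\mathbb R$. Every solution of (1.1) is invariant under the rotations that generate $\Gamma$. If $M$ is a space form, the solution is totally umbilic. In particular, in $\mathbb R^3$ it is a flat disc or a spherical cap.*

In $\mathbb E(\kappa,\tau)$ this comes from an inequality for discs with arbitrary boundary. Let $\xi$ be the unit vertical Killing field and $\mathfrak a$ the pull-back of the area form of $M^2(\kappa)$. A bar denotes the mean over the boundary with respect to arclength $d\ell$. We now allow $\kappa=4\tau^2$, so that $\mathbb R^3=\mathbb E(0,0)$ is included.

**Theorem 1.2.** *Let $f:D\to\mathbb E(\kappa,\tau)$ be an immersion of constant mean curvature. Let $L$ be the length of its boundary, $A=\int_Df^*\mathfrak a$, $\eta$ the outward unit conormal, and $v=\langle\eta,\xi\rangle$. Then*

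$$L\int_{\partial D}(v-\bar v)^2\,d\ell\ \le\ L^2-4\pi A+(\kappa-4\tau^2)A^2.\tag{1.2}$$

Neither $H$ nor the area of the disc appears in (1.2). For a plane curve in $\mathbb R^3$, the right side is the isoperimetric deficit.

For the next two results, $\Gamma$ is the unit circle in $\mathbb R^3$, centred at the origin, with Frenet frame $(T,P,B)$. Write the inward conormal as $\nu=xP+yB$, and put

$$V=\overline{(x-\bar x)^2+(y-\bar y)^2}=1-\bar x^2-\bar y^2 .$$

Thus $V=0$ exactly when the contact angle is constant. The first result allows the mean curvature to vary.

**Theorem 1.3.** *There is an absolute constant $C$ such that, for every immersed disc in $\mathbb R^3$ whose boundary is mapped diffeomorphically onto $\Gamma$, and every constant $H_0\neq0$,*

$$V\le\frac{C}{|H_0|}\int_D|H-H_0|\,d\mu .$$

The second result identifies the obstruction in higher genus. For constant $H$, the flux $F(\gamma)=\int_\gamma(N\times df+Hf\times df)$ depends only on the homology class of the cycle $\gamma$.

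**Theorem 1.4.** *Let $\Sigma$ be a compact connected oriented surface of genus $g$. Let $f:\Sigma\to\mathbb R^3$ be an immersion of constant mean curvature that maps $\partial\Sigma$ diffeomorphically onto $\Gamma$. Let $a_j,b_j$ be a symplectic basis of $H_1(\Sigma)$, and let $x_n$ be the Fourier coefficients of $x$. Then*

$$\sum_{j=1}^g\langle F(a_j)\times F(b_j),B\rangle=\pi V+\pi\sum_{|n|\ge2}\frac{|x_n|^2}{n^2-1}.\tag{1.3}$$

*The left side is therefore positive unless $f$ is a flat disc or a spherical cap.*

The companion conjecture of [BEMR], on embedded surfaces of arbitrary genus, is not settled here.

The method comes from the work of Jost, Lin and Wang on the Toda system [JLW]. Moving planes are unavailable there too. They attach a flat connection to a solution, compute its holonomy along a circle from the data on that circle, and use the triviality of the holonomy to pin down the local mass. For variable coefficients they bound the holonomy by the curvature in a radial gauge. We do the same along $\partial D$, with the contact angle as the unknown. The further observation is that, by the flux formula, the boundary path is no longer than the shortest path with the required holonomy. It must then be a shortest path, and this makes the angle constant.

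The connections themselves are known. They underlie the correspondences of Lawson [La] and Daniel [Da]. The flux formula is also standard [KKS], and Hopf projections of conjugate boundary curves were used in [GKS]. The author recalls, but cannot give an exact reference for, recent work on Brezis's uniqueness problem for harmonic maps from the disc to $S^2$ [Br]. It combines a potential for a conserved current with the planar isoperimetric inequality, and Section 6 is an argument of that kind. The author has not been able to check the latest preprints on (1.1), and claims no priority for any special case that may have appeared in them.

Section 2 collects the facts we need about the boundary, and Section 3 introduces the connections. Section 4 treats space forms and proves Theorem 1.3. Section 5 proves Theorem 1.2 and completes the proof of Theorem 1.1. Section 6 proves Theorem 1.4. Two inequalities for curves are proved in the Appendix.

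## 2. Boundary behavior

In this section $\Sigma$ is compact, connected and oriented, and the immersion $f$ maps $\partial\Sigma$ diffeomorphically onto a circle $\Gamma$. We parametrize $\Gamma$ by the rotation angle $s\in[0,2\pi]$. Reversing the orientation of $\Sigma$ only changes the signs of $N$ and $H$. So we may assume that the positive unit tangent $T$ points in the direction of increasing $s$. The inward conormal is $\nu=N\times T=-\eta$. Let $\mathrm{sn}_k$ solve $u''+ku=0$ with $u(0)=0$, $u'(0)=1$.

In $M^3(c)$, the curve $\Gamma$ is a geodesic circle of radius $r$ in a totally geodesic surface $\Pi$, with $r\le\pi/2$ if $c=1$. Put $R=\mathrm{sn}_c(r)$ and $R'=\mathrm{sn}_c'(r)$, so that $R'^2+cR^2=1$. Let $P$ be the inward unit normal of $\Gamma$ in $\Pi$, and let $B=T\times P$. Then $d\ell=R\,ds$ and

$$\nabla_sT=R'P,\qquad\nabla_sP=-R'T,\qquad\nabla_sB=0.\tag{2.1}$$

As before, write $\nu=xP+yB$. Then $N=xB-yP$.

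**Lemma 2.1.** *If $H$ is constant, then $R'\bar y+HR=0$. If $c=0$, $r=1$ and $H$ is arbitrary, then for every constant $H_0$,*

$$|\bar y+H_0|\le\frac1\pi\int_\Sigma|H-H_0|\,d\mu .$$

*Proof.* Let $Y$ be the Killing field of translations along the axis of $\Gamma$. On $\Pi$ it is normal to $\Pi$, with normal component $\mathrm{sn}_c'(\rho)$ at distance $\rho$ from the centre. Since $\operatorname{div}Y=0$ and $H_2(M)=0$, its flux through $f$ equals its flux through the geodesic disc in $\Pi$, which is $\pi R^2$. Integrating $\operatorname{div}_\Sigma Y^\top=2H\langle Y,N\rangle$ gives

$$-2\pi RR'\bar y=2\pi H_0R^2+2\int_\Sigma(H-H_0)\langle Y,N\rangle\,d\mu .$$

Both assertions follow. ∎

The next lemma holds for every $M$ under consideration. It reduces Theorem 1.1 to a statement about the boundary.

**Lemma 2.2.** *Suppose that $H$ is constant and that $\nu$ is invariant under the rotations along $\Gamma$. Then $f$ is rotationally invariant. If $M$ is a space form, $f$ is totally umbilic. In $\mathbb R^3$ it is a flat disc or a spherical cap.*

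*Proof.* Let $Z$ be the Killing field of the rotations. The function $u=\langle Z,N\rangle$ solves the Jacobi equation

$$\Delta u+\big(|II|^2+\mathrm{Ric}(N,N)\big)u=0,$$

and it vanishes on $\partial\Sigma$. Along $\Gamma$ the normal $N$ is invariant, so $\nabla_ZN=\nabla_NZ$. By the symmetry of $II$ and the Killing equation,

$$\partial_\nu u=\langle\nabla_\nu Z,N\rangle+\langle\nu,\nabla_ZN\rangle=\langle\nabla_\nu Z,N\rangle+\langle\nu,\nabla_NZ\rangle=0.$$

Extend the metric and the potential beyond $\partial\Sigma$, and extend $u$ by zero. This gives a $W^{2,\infty}$ solution that vanishes on an open set, so $u\equiv0$ by unique continuation [Ar]. Hence $Z$ lifts to a vector field on $\Sigma$ tangent to $\partial\Sigma$, and $f$ intertwines its flow with the rotations.

In a space form, $x$ and $y$ are constant. By (2.1) and Lemma 2.1,

$$II(T,T)=-R'y/R=H,\qquad II(T,\nu)=0 .$$

So the holomorphic Hopf differential vanishes on $\partial\Sigma$, and hence everywhere.

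In $\mathbb R^3$, the map $f$ is then a local diffeomorphism into a round sphere or a plane; in the second case we add the point at infinity. A collar of $\partial\Sigma$ is mapped to one side of $\Gamma$. Attaching the disc on the other side produces a covering of $S^2$, which must be a diffeomorphism. ∎

Finally we describe the circles in $\mathbb E(\kappa,\tau)$. Let $\vartheta=\langle\xi,\cdot\rangle$. We orient the space by $\mathfrak a\wedge\vartheta$, and fix the sign of $\tau$ by $d\vartheta=2\tau\mathfrak a$. In cylindrical coordinates about a fibre, the metric is

$$dr^2+R^2ds^2+(dt+2\tau q\,ds)^2,\qquad R=\mathrm{sn}_\kappa(r),\quad q=\int_0^r\mathrm{sn}_\kappa .$$

Note that $R^2=2q-\kappa q^2$. A circle is a curve on which $r$ and $t$ are constant and $R>0$. Its projection bounds a disc of area $A_0=2\pi q$, and its length satisfies

$$L^2=4\pi^2(R^2+4\tau^2q^2)=4\pi A_0-(\kappa-4\tau^2)A_0^2.\tag{2.2}$$

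## 3. Geometric interpretations

Let $f:D\to M^3(c)$ be an immersion. For $b\in\mathbb R$, define a metric connection on $f^*TM$ by

$$\nabla^b_Xw=\nabla_Xw+b\,\big(N\times df(X)\big)\times w .$$

**Proposition 3.1.** *On a positive orthonormal pair $e_1,e_2$, the curvature of $\nabla^b$ is*

$$w\mapsto(b^2-2Hb-c)\,N\times w .$$

*Proof.* The curvature of $\nabla$ is $w\mapsto-c\,N\times w$. The form $\beta=N\times df$ has $\beta(e_1)=e_2$ and $\beta(e_2)=-e_1$. Hence $d^\nabla\beta(e_1,e_2)=-2HN$ and $\beta(e_1)\times\beta(e_2)=N$. Add the three contributions. ∎

Fix a global positive orthonormal frame of $M^3(c)$, and identify $\mathbb R^3$ with the imaginary quaternions. Then $\nabla^b=d+\mathcal A\times{}$ for an $\mathbb R^3$-valued one-form $\mathcal A$. This connection lifts to the connection $d+\frac12\mathcal A$ on quaternion-valued functions, acting by left multiplication. The lift has curvature

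$$\mathcal F=\tfrac12(b^2-2Hb-c)\,N\,d\mu.\tag{3.1}$$

The following estimate is the radial gauge argument of [JLW, Section 4].

**Lemma 3.2.** *If $\psi:[0,2\pi]\to S^3$ is parallel along $\partial D$ for the lifted connection, then*

$$\operatorname{dist}\big(\psi(2\pi),\psi(0)\big)\le\int_D|\mathcal F| .$$

*Proof.* A gauge transformation with values in $S^3$ changes neither side. Use polar coordinates $(\rho,t)$ and the gauge given by parallel transport along rays. The connection form becomes $\alpha\,dt$, with $\alpha(0,t)=0$ and $\partial_\rho\alpha=\mathcal F_{\rho t}$. Thus $|\partial_t\psi|=|\alpha(1,t)|\le\int_0^1|\mathcal F_{\rho t}|\,d\rho$. Integrate in $t$. ∎

Now let $f:D\to\mathbb E(\kappa,\tau)$ have constant mean curvature. Choose a positive orthonormal frame of the horizontal bundle along $f$. Let $\omega=\omega^1+i\omega^2$ be the horizontal part of $df$ in this frame, and let $\varpi$ be the connection form induced from $M^2(\kappa)$. Omitting $f^*$, we have $\mathfrak a=\frac i2\omega\wedge\bar\omega$, where the bar on a form denotes conjugation. The structure equations are

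$$d\omega+i\varpi\wedge\omega=0,\qquad d\varpi=-\kappa\,\mathfrak a,\qquad d\vartheta=2\tau\,\mathfrak a.\tag{3.2}$$

Let $*$ be the Hodge star of the induced metric. For one-forms,

$$*\alpha\wedge*\alpha'=\alpha\wedge\alpha',\qquad *\alpha\wedge\alpha'=-\alpha\wedge*\alpha' ,$$

and $*\alpha(T)=\alpha(\eta)$ on $\partial D$.

**Lemma 3.3.** *We have*

$$d*\vartheta=2H\mathfrak a,\qquad d*\omega+i\varpi\wedge*\omega=2iH\,\vartheta\wedge\omega+2i\tau*\vartheta\wedge\omega.\tag{3.3}$$

*Proof.* Take a variation of $f$ supported in the interior, with horizontal component $Y_h\in\mathbb C$ and vertical component $Y_v\in\mathbb R$. By Cartan's formula and (3.2), up to a rotation of the frame,

$$\delta\omega=dY_h+i\varpi Y_h,\qquad\delta\vartheta=dY_v+2\tau\operatorname{Im}(\bar Y_h\omega).$$

So the first variation of the Dirichlet energy, with the metric on $D$ fixed, is

$$-\int_D\operatorname{Re}\Big(\bar Y_h\big(d*\omega+i\varpi\wedge*\omega-2i\tau*\vartheta\wedge\omega\big)\Big)-\int_DY_v\,d*\vartheta .$$

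It also equals $-2H\int_D\langle Y,N\rangle\,d\mu$. The horizontal and vertical components of $N\,d\mu$ are $i\vartheta\wedge\omega$ and $\mathfrak a$. Comparing the two expressions gives (3.3). ∎

Set

$$\Psi=*\omega,\qquad\gamma=\varpi+2\tau\vartheta-2H*\vartheta,\qquad K=\kappa-4\tau^2+4H^2 .$$

**Proposition 3.4.** *There is a smooth map $u:D\to M^2(K)$ such that $|du(X)|=|\Psi(X)|$ for every tangent vector $X$, and the area form pulls back under $u$ to $\mathfrak a$.*

*Proof.* The right side of the second equation in (3.3) equals $2iH*\vartheta\wedge\Psi-2i\tau\,\vartheta\wedge\Psi$. Together with (3.2) and the first equation in (3.3), this gives

$$d\Psi+i\gamma\wedge\Psi=0,\qquad d\gamma=-K\mathfrak a,\qquad\mathfrak a=\tfrac i2\Psi\wedge\bar\Psi .$$

These are the Maurer–Cartan equations of the group of orientation-preserving isometries of $M^2(K)$, identified with its positive orthonormal frame bundle. So $(\Psi,\gamma)$ is a flat connection for this group. Its holonomy is trivial because $D$ is simply connected. Hence there is a map from $D$ to the frame bundle under which the canonical form and the connection form pull back to $\Psi$ and $\gamma$. Let $u$ be its projection to $M^2(K)$. ∎

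Geometrically, $u$ is the projection to the base of Daniel's conjugate sister surface.

## 4. Rigidity: Space forms

We treat constant $H$ first, and then indicate the changes for variable $H$.

*Proof of Theorem 1.1 in $M^3(c)$.* By Lemma 2.2, it suffices to show that $x$ and $y$ are constant.

**Step 1.** We express parallel transport for $\nabla^b$ in the frame $(T,P,B)$. By (2.1), the connection along $\Gamma$ is $\frac d{ds}+\Omega\times{}$, where

$$\Omega=R'B+bR\,\nu=(0,\ bRx,\ R'+bRy).\tag{4.1}$$

Relative to the global frame, $(T,P,B)$ is a loop in $SO(3)$. Shrinking $\Gamma$ to its centre deforms this loop into one full turn about the axis. So a lift $\Phi:[0,2\pi]\to S^3$ of the loop satisfies $\Phi(2\pi)=-\Phi(0)$.

Let $\psi$ be as in Lemma 3.2, and put $\chi=\Phi^{-1}\psi$. Then

$$\chi'=-\tfrac12\Omega\chi,\qquad\operatorname{dist}\big(\chi(2\pi),-\chi(0)\big)\le\int_D|\mathcal F|.\tag{4.2}$$

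**Step 2.** Suppose that the equation $b^2-2Hb=c$ has a real root $b\neq0$. For this $b$ we have $\mathcal F=0$, so $\chi$ joins two antipodal points of $S^3$. Moreover,

$$|\Omega|^2=R'^2+2bRR'y+b^2R^2=1+2bR\,(R'y+HR).$$

By Lemma 2.1, the mean of $|\Omega|^2$ is exactly $1$. Lemma 7.1 with $\sigma=0$ shows that $\Omega$ is constant. Since $bR\ne0$, (4.1) shows that $x$ and $y$ are constant.

**Step 3.** A nonzero real root exists unless $c=H=0$, or $c=-1$ and $|H|<1$. These two cases are known, and we include the argument. In the first, the height over $\Pi$ is harmonic, so $f$ is planar.

In the second, use the hyperboloid model. Let $e_0$ be the centre of $\Gamma$, and note that $B$ is a constant vector. Define $m\ge0$ by $|H|=m/\sqrt{1+m^2}$, and put

$$w_\pm=-\frac m{\cosh r}\,e_0\pm\lambda B,\qquad\lambda=\Big(1+\frac{m^2}{\cosh^2r}\Big)^{1/2}.$$

These are unit spacelike vectors, and $h=\langle f,w_\pm\rangle$ equals $m$ on $\partial D$. Suppose that $h$ had an interior maximum greater than $m$. At that point $\langle N,w_\pm\rangle^2=1+h^2$, and so

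$$\Delta h=2h+2H\langle N,w_\pm\rangle\ge2h-2|H|\sqrt{1+h^2}>0,$$

which is impossible.

Hence $h\le m$, and $\langle\nu,w_\pm\rangle\le0$ on $\partial D$. As $\langle P,w_\pm\rangle=-m\tanh r$, this says that $\lambda|y|\le mx\tanh r$. Squaring and using $x^2=1-y^2$ gives $|y|\le|H|\tanh r$. But $\bar y=-H\tanh r$ by Lemma 2.1. Thus $y$ is constant, and so is $x$ by continuity. ∎

*Proof of Theorem 1.3.* Put $\varepsilon=\int_D|H-H_0|\,d\mu$ and $\sigma=2|H_0|\varepsilon$, and take $b=2H_0$. Step 1 did not use the constancy of $H$. By (3.1), $\int_D|\mathcal F|=\sigma$. By (4.1) and Lemma 2.1,

$$\overline{|\Omega|^2}=1+4H_0(\bar y+H_0)\le1+\sigma .$$

If $\sigma\le1$, then (4.2) and Lemma 7.1 give

$$4H_0^2V=\overline{|\Omega-\bar\Omega|^2}\le C\sigma,$$

which is the assertion.

Suppose that $\sigma>1$. If $|H_0|\le2$, then $\varepsilon/|H_0|>1/8$. If $|H_0|>2$, Lemma 2.1 gives $\varepsilon\ge\pi(|H_0|-1)\ge\pi|H_0|/2$. In both cases the assertion follows from $V\le1$. ∎

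## 5. Rigidity: The spaces $\mathbb E(\kappa,\tau)$

*Proof of Theorem 1.2.* Let $u$ be the map of Proposition 3.4, and let $L_*$ be the length of the closed curve $u|_{\partial D}$. On $\partial D$,

$$|du(T)|^2=|\omega(\eta)|^2=1-v^2 .$$

By (3.3) and Stokes' theorem,

$$L\bar v=\int_{\partial D}*\vartheta=2HA .$$

The Cauchy–Schwarz inequality now gives

$$L_*^2\le L\int_{\partial D}(1-v^2)\,d\ell=L^2-4H^2A^2-L\int_{\partial D}(v-\bar v)^2\,d\ell.\tag{5.1}$$

On the other hand, the algebraic area of $u$ is $A$. By Lemma 7.2,

$$L_*^2\ge4\pi A-(\kappa-4\tau^2+4H^2)A^2 .$$

The terms $4H^2A^2$ cancel, and (1.2) follows. ∎

*Proof of Theorem 1.1 in $\mathbb E(\kappa,\tau)$.*

**Step 1.** Suppose that $\kappa\le0$ or $\tau\ne0$. If $\kappa\le0$, the base is contractible, so $A=A_0$. If $\tau\ne0$, then $2\tau A=\int_{\partial D}\vartheta=2\tau A_0$, so again $A=A_0$. By (2.2), the right side of (1.2) vanishes. Hence $v$ is constant.

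**Step 2.** Suppose that $\kappa>0$ and $\tau=0$. The disc may wrap around the base, and we only know that $A=A_0+4\pi j/\kappa$ for some $j\in\mathbb Z$. For $k>0$, put

$$G(k)=4\pi\Big(A-\frac{4\pi j}k\Big)-k\Big(A-\frac{4\pi j}k\Big)^2=4\pi(1+2j)A-kA^2-\frac{16\pi^2j(j+1)}k .$$

Then $L^2=G(\kappa)$ by (2.2). Since $K=\kappa+4H^2>0$, Lemma 7.2 gives $L_*^2\ge G(K)$. By (5.1),

$$L\int_{\partial D}(v-\bar v)^2\,d\ell\le G(\kappa)-G(K)-4H^2A^2=-16\pi^2j(j+1)\Big(\frac1\kappa-\frac1K\Big)\le0 .$$

So $v$ is constant in this case as well.

**Step 3.** The normal plane of $\Gamma$ has the rotation-invariant orthonormal basis $\partial_r$, $n=\partial_r\times T$. Here $\langle\partial_r,\xi\rangle=0$, and $\langle n,\xi\rangle=2\pi R/L$ is a nonzero constant. Since $v$ is constant, so is the component of $\eta$ along $n$. The component along $\partial_r$ is continuous and has constant square, so it is constant too. Thus $\nu=-\eta$ is invariant under the rotations, and Lemma 2.2 completes the proof. ∎

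## 6. Surfaces of higher genus

In positive genus the boundary holonomy is a product of commutators and need not be trivial. This suggests the pairing of periods in (1.3), which we compute directly.

*Proof of Theorem 1.4.* The form $\theta=N\times df+Hf\times df$ is closed, because $d(N\times df)=-2HN\,d\mu$ and $d(f\times df)=2N\,d\mu$. Choose coordinates with $B=(0,0,1)$, and put

$$z=\langle f,B\rangle,\qquad h=\langle f,N\rangle,\qquad n=\langle N,B\rangle .$$

For a positive orthonormal pair, $\theta(e_1)=e_2+Hf\times e_1$ and $\theta(e_2)=-e_1+Hf\times e_2$. Their cross product is $N+H(f+hN)+H^2hf$. Also

$$\operatorname{div}_\Sigma\big(zf^\top-|f|^2B^\top\big)=z+hn+2Hhz-2H|f|^2n .$$

Hence the first two components of $\theta$ satisfy

$$\theta_1\wedge\theta_2=\Big(n+H\operatorname{div}_\Sigma\big(zf^\top-|f|^2B^\top\big)+H^2\big\langle2|f|^2B-zf,\,N\big\rangle\Big)\,d\mu .$$

The fields $B$ and $2|p|^2B-\langle p,B\rangle p$ are divergence free on $\mathbb R^3$, and each has flux $\pi$ through the flat unit disc. The divergence term integrates to $2\pi\bar y$, which equals $-2\pi H$ by Lemma 2.1. Therefore

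$$\int_\Sigma\theta_1\wedge\theta_2=\pi(1-H^2)=\pi(V+\bar x^2).\tag{6.1}$$

Since $\theta$ is closed, its period along $\partial\Sigma$ vanishes. So $\theta_1+i\theta_2=d\beta$ near $\partial\Sigma$, for a function $\beta=\beta_1+i\beta_2$. On the boundary $\beta'(s)=-x(s)e^{is}$. As $\beta$ is periodic and $x$ is real, $x_{\pm1}=0$. The signed area enclosed by $\beta$ is

$$\int_{\partial\Sigma}\beta_1\,d\beta_2=\pi\sum_{k\ne-1}\frac{|x_k|^2}{k+1}=\pi\bar x^2-\pi\sum_{|k|\ge2}\frac{|x_k|^2}{k^2-1}.\tag{6.2}$$

Riemann's bilinear relation reads

$$\int_\Sigma\theta_1\wedge\theta_2=\sum_{j=1}^g\langle F(a_j)\times F(b_j),B\rangle+\int_{\partial\Sigma}\beta_1\,d\beta_2 .$$

Inserting (6.1) and (6.2) gives (1.3). If the left side of (1.3) is not positive, then $V=0$, and Lemma 2.2 applies. ∎

## 7. Appendix. Two inequalities for curves

**Lemma 7.1.** *Let $\Omega:[0,2\pi]\to\mathbb R^3$ be continuous, and let $\chi:[0,2\pi]\to S^3$ solve $\chi'=-\frac12\Omega\chi$. Suppose that, for some $\sigma\in[0,1]$,*

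$$\operatorname{dist}\big(\chi(2\pi),-\chi(0)\big)\le\sigma,\qquad\overline{|\Omega|^2}\le1+\sigma .$$

*Then $\overline{|\Omega-\bar\Omega|^2}\le C\sigma$, with an absolute constant $C$.*

*Proof.* Choose an imaginary quaternion $w$ with $|w|\le\sigma$ and $\chi(2\pi)e^w=-\chi(0)$. Replacing $\chi$ by $\chi e^{sw/2\pi}$ changes $\Omega$ pointwise by at most $\sigma/\pi$. So we may assume that $\chi(2\pi)=-\chi(0)$ and $\overline{|\Omega|^2}\le1+C\sigma$.

Expand $\chi=\sum\chi_n$ over odd $n\ge1$, where $\chi_n$ is a combination of $\cos\frac{ns}2$ and $\sin\frac{ns}2$. In the normalized $L^2$ norm,

$$\sum_n\frac{n^2-1}4\|\chi_n\|^2=\|\chi'\|^2-\frac14\|\chi\|^2=\frac14\big(\overline{|\Omega|^2}-1\big)\le C\sigma .$$

Thus $\zeta=\chi-\chi_1$ satisfies $\|\zeta\|^2+\|\zeta'\|^2\le C\sigma$.

Let ${}^\dagger$ denote quaternionic conjugation. Since $\chi_1''=-\chi_1/4$, the derivative of $\chi_1'\chi_1^\dagger$ is real, so $\operatorname{Im}(\chi_1'\chi_1^\dagger)$ is constant. Now

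$$\Omega=-2\operatorname{Im}(\chi'\chi^\dagger)=-2\operatorname{Im}(\chi_1'\chi_1^\dagger)-2\operatorname{Im}\big(\zeta'\chi^\dagger+\chi_1'\zeta^\dagger\big).$$

Here $|\chi|=1$, and $|\chi_1'|$ is bounded by an absolute constant. So $\Omega$ lies within $C\sqrt\sigma$ of a constant in $L^2$. ∎

The second lemma is the known extension of the isoperimetric inequality to curves with self-intersections. We deduce it from the classical statement [Os]: a piecewise smooth simple closed curve of length $l$ that bounds a region of area $t$ in $M^2(K)$ satisfies $l^2\ge4\pi t-Kt^2$.

**Lemma 7.2.** *Let $u:D\to M^2(K)$ be smooth, with algebraic area $A$ and boundary length $L_*$. Then $L_*^2\ge4\pi A-KA^2$. If $K>0$, the same inequality holds with $A$ replaced by $A-4\pi j/K$, for every $j\in\mathbb Z$.*

*Proof.* Let $\varphi(t)=\sqrt{4\pi t-Kt^2}$, defined on $[0,\infty)$ if $K\le0$ and on $[0,2\pi/K]$ if $K>0$. This function is nondecreasing and vanishes at $0$. It is concave, since $\varphi''=-4\pi^2/\varphi^3$.

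Put $I(t)=\varphi(|t|)$ if $K\le0$, and $I(t)=\varphi\big(\operatorname{dist}(t,\frac{4\pi}K\mathbb Z)\big)$ if $K>0$. Then $I$ is continuous and subadditive, and $I(t)^2\ge4\pi t-Kt^2$ for all real $t$. As $I$ has period $4\pi/K$ when $K>0$, both assertions follow from $L_*\ge I(A)$.

To prove this, approximate $u|_{\partial D}$ by geodesic polygons in general position, with convergence of the lengths and of the algebraic areas. Each polygon splits into finitely many simple closed polygons. Their lengths add, and so do their signed areas, modulo $4\pi/K$ when $K>0$. Apply the classical inequality to each piece, use subadditivity, and pass to the limit. ∎
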